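\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand\Aut{\mathrm{Aut}} \newcommand\Cay{\mathrm{Cay}} \newcommand\AGL{\mathrm{AGL}}
\newcommand\bbF{\mathbb{F}} \newcommand\bbZ{\mathbb{Z}}
\newcommand\calC{\mathcal{C}} \newcommand\calL{\mathcal{L}}
\newcommand\frg{\mathfrak{g}} \newcommand\frh{\mathfrak{h}}
\newcommand\frk{\mathfrak{k}} \newcommand\frr{\mathfrak{r}}
\newcommand\Ga{\Gamma} \newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title[Recognizing Cayley graphs]{The complexity of recognizing Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph is a Cayley graph exactly when its automorphism group has a regular subgroup. We show that this property cannot be tested in polynomial time unless the Exponential Time Hypothesis fails. More precisely, we turn a $3$-CNF formula with $N$ clauses into a vertex-transitive graph on $2^{O(\sqrt N)}$ vertices that is a Cayley graph if and only if the formula is satisfiable. Under the hypothesis, this gives a lower bound of $n^{\Omega(\log n)}$ for graphs on $n$ vertices, even if the automorphism group is solvable and is supplied with the graph. We also prove that it is NP-complete to decide whether a transitive permutation group has a regular subgroup, already for $p$-groups of degree $p^4$.
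\end{abstract}

\maketitle

\section{Introduction}

Throughout, groups are finite, graphs are finite, undirected and without loops or multiple edges, and logarithms are to the base $2$. A permutation group is \emph{regular} if it is transitive and its point stabilizers are trivial. Given a group $H$ and a subset $S=S^{-1}$ of $H\setminus\{1\}$, the graph $\Cay(H,S)$ has the elements of $H$ as vertices and the pairs $\{x,sx\}$ with $x\in H$ and $s\in S$ as edges. A \emph{Cayley graph} is a graph isomorphic to some $\Cay(H,S)$. By a theorem of Sabidussi~\cite{Sab}, a graph $\Ga$ is a Cayley graph if and only if $\Aut(\Ga)$ has a regular subgroup. So Cayley graphs are vertex-transitive, and the Petersen graph shows that the converse fails.

Much work has gone into separating the two classes. Su and Xia~\cite{SX} recently proved the conjecture of McKay and Praeger~\cite{MP} that almost all vertex-transitive graphs are Cayley graphs. For a particular graph, the question is whether a vertex stabilizer is a factor in an exact factorization of the automorphism group. See Godsil~\cite{Godsil} for Kneser graphs, Liebeck, Praeger and Saxl~\cite{LPS} for primitive groups, and Pan, Xia and Yin~\cite{PXY} for $2$-arc-transitive graphs containing a regular alternating group.

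Less is known about algorithms. Evdokimov and Ponomarenko~\cite{EP} recognize Cayley graphs on cyclic groups in polynomial time, and Nedela and Ponomarenko~\cite{NP} do the same for abelian groups of order $4p$. The problem is easy if the edges come coloured by the generators~\cite{BFGMR}. By the theorem of Babai~\cite{Babai}, generators of $\Aut(\Ga)$ can be found in quasipolynomial time, so one is led to look for regular subgroups of a given permutation group. Muzychuk and Ponomarenko~\cite{MuP} find the cyclic ones, up to conjugacy, in polynomial time. In contrast, Evdokimov, Muzychuk and Ponomarenko~\cite{EMP} constructed groups of degree $p^3$ with at least $p^{p-2}$ conjugacy classes of regular elementary abelian subgroups. This shows that the classes cannot always be listed quickly, but it does not say how hard it is to find one. Behind all of these results lies the following problem.

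\vskip0.1in
\noindent\textbf{Problem A.} Can one decide in polynomial time whether a given graph is a Cayley graph, or whether a given transitive permutation group has a regular subgroup?
\vskip0.1in

Both decision problems belong to NP. As far as we know, no superpolynomial lower bound has been proved for either under a standard hypothesis. Related problems, such as the existence of a fixed-point-free automorphism~\cite{Lubiw}, are NP-complete, but the instances used there are far from vertex-transitive. The difficulty is to store an arbitrary formula in a small object all of whose points look alike.

In this paper we answer both parts of Problem~A in the negative: the first under the Exponential Time Hypothesis (ETH, see Subsection~\ref{sub:sat}), and the second under $\mathrm{P}\ne\mathrm{NP}$.

\begin{theorem}\label{thm:graph}
There is an algorithm which, given a $3$-CNF formula $\varphi$ with $N$ clauses, runs in time $2^{O(\sqrt N)}$ and returns a graph $\Ga$ and generators of $\Aut(\Ga)$ such that the following hold:
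\begin{enumerate}[\rm (a)]
\item $\Ga$ is connected and vertex-transitive, and has $2^{O(\sqrt N)}$ vertices;
\item $\Aut(\Ga)$ is solvable;
\item $\Ga$ is a Cayley graph if and only if $\varphi$ is satisfiable.
\end{enumerate}
\end{theorem}

Thus a polynomial-time test for Cayley graphs would solve $3$-SAT in time $2^{O(\sqrt N)}$. The quantitative form of this statement is as follows.

\begin{corollary}\label{cor:eth}
Assume ETH. Then there is a constant $c>0$ such that no algorithm decides in time $O(n^{c\log n})$ whether a graph on $n$ vertices is a Cayley graph. This remains true for connected vertex-transitive graphs with solvable automorphism group, even if generators of that group are part of the input.
\end{corollary}

The method has a parallel in the work of Pan, Xia and Yin~\cite{PXY}. They show that a graph is a Cayley graph by exhibiting an exact factorization built from a one-dimensional affine group~\cite[Section~5]{PXY}. To restrict the possibilities they pass to a normal quotient. The quotient group then acts on chief factors of the kernel, whose orders are limited by the number of vertices, and so it acquires a modular representation of small dimension~\cite[Lemma~2.9 and Section~4]{PXY}. Our argument runs in the opposite direction. We build a graph that is a Cayley graph precisely when a quotient of its automorphism group has a representation of prescribed small dimension with some prescribed values. For the quotient we take a subdirect product of copies of the sharply $2$-transitive group $\AGL_1(5)$, whose small representations turn out to encode satisfiability.

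Two ideas are borrowed. Imposing linear equations on the automorphisms of a graph goes back to Cai, F\"urer and Immerman~\cite{CFI}. Grouping variables and constraints by greedy colouring, as in Lemma~\ref{lem:grid}, is a device from lower bounds under ETH; see~\cite{Cygan}.

For permutation groups we obtain a polynomial-time reduction, using groups similar in spirit to those of~\cite{EMP}.

\begin{theorem}\label{thm:group}
It is NP-complete to decide whether a transitive permutation group, given by generating permutations, has a regular subgroup. This holds already for $p$-groups of degree $p^4$, where the prime $p$ varies, and it also holds if the regular subgroup is required to be elementary abelian.
\end{theorem}

The reduction in Theorem~\ref{thm:graph} is subexponential but not polynomial, and the groups in Theorem~\ref{thm:group} are not claimed to be automorphism groups of graphs. So we do not prove that recognizing Cayley graphs is NP-complete, and we do not exclude a quasipolynomial algorithm.

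Section~\ref{sec:pre} collects the tools that we need. In Section~\ref{sec:partial} we attach a graph to each partial representation and determine when it is a Cayley graph. Theorem~\ref{thm:graph} and Corollary~\ref{cor:eth} are proved in Section~\ref{sec:graph}, and Theorem~\ref{thm:group} in Section~\ref{sec:group}.

\section{Preliminaries}\label{sec:pre}

Permutations and linear maps act on the right, except where we say otherwise. The $i$-th coordinate of a vector $x$ is $x(i)$. The standard basis of $\bbF_p^m$ is $e_1,\dots,e_m$, and $\mathbf 1=e_1+\dots+e_m$.

\subsection{Satisfiability}\label{sub:sat}

A \emph{$3$-CNF formula} is a conjunction of clauses, each a disjunction of three literals, not necessarily distinct. Deciding whether such a formula is satisfiable is NP-complete~\cite{Cook}. The Exponential Time Hypothesis of Impagliazzo and Paturi~\cite{IP} says that, for some $\delta>0$, formulas in $k$ variables cannot be decided in time $O(2^{\delta k})$. By the sparsification lemma~\cite{IPZ}, it is equivalent to the same statement with the number of clauses in place of the number of variables. We use it in the latter form.

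\subsection{Lie algebras and $p$-groups}

We need the matrix case of the Lazard correspondence; see~\cite[Chapters~9 and~10]{Khukhro}.

\begin{theorem}\label{thm:lazard}
Let $\frg$ be a Lie algebra of matrices over $\bbF_p$ such that every product of $p$ elements of $\frg$ is zero, and put $\exp x=\sum_{j<p}x^j/j!$. Then $\exp$ is a bijection from $\frg$ onto a group $G$ of exponent dividing $p$, and its inverse is the truncated logarithm. The subgroups of $G$ are precisely the sets $\exp\frr$ with $\frr$ a subalgebra of $\frg$. Two elements of $\frg$ commute if and only if their images in $G$ commute.
\end{theorem}

\subsection{Some technical lemmas}

The first two lemmas put satisfiability into the forms used in Sections~\ref{sec:graph} and~\ref{sec:group}, respectively.

\begin{lemma}\label{lem:grid}
Let $\varphi$ be a $3$-CNF formula with $N$ clauses, and let $m\ge26\lceil\sqrt N\rceil$. In time polynomial in $m$, one can compute nonempty affine subspaces $P_1,\dots,P_m$ and $P_1',\dots,P_m'$ of $\bbF_5^m$ with the following property. The formula $\varphi$ is satisfiable if and only if there is an $m\times m$ matrix over $\bbF_5$, with no zero entry, whose $i$-th row lies in $P_i$ and whose $j$-th column lies in $P_j'$ for all $i$ and $j$.
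\end{lemma}

\begin{proof}
We first write down a system of affine equations over $\bbF_5$. For each occurrence of a variable in $\varphi$ take unknowns $z,z',z''$ and the equations $z'=z+1$ and $z''=z+2$. These three unknowns are all nonzero exactly when $z\in\{1,2\}$. We read $z=2$ as true, so that the corresponding literal has value $z-1$ if it is positive and $2-z$ if it is negated. If $z_1,z_2,\dots$ belong to the occurrences of one variable, add the equations $z_1=z_2$, $z_2=z_3$, and so on. For each clause take a new unknown and equate it to the sum of the values of the three literals. Since this sum lies in $\{0,1,2,3\}$, it is nonzero exactly when the clause is satisfied.

Hence $\varphi$ is satisfiable if and only if the system has a solution with all unknowns nonzero. There are $10N$ unknowns. Each equation involves between two and four of them, and each unknown occurs in at most five equations.

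Put $h=\lceil\sqrt N\rceil$. Each unknown shares an equation with at most $15$ others. Colour the unknowns greedily with $16$ colours so that those in a common equation get different colours, and cut each colour class into parts of size at most $h$. This can be done with at most $10h+16\le m$ parts. Each equation meets at most four parts, and each part meets at most $5h$ equations. So we can colour the equations greedily with $20h\le m$ colours in such a way that no two equations of the same colour meet a common part.

For given $i$ and $j$, at most one equation of colour $j$ meets the $i$-th part, and it does so in a single unknown. When this happens, label the cell $(i,j)$ of an $m\times m$ array by that unknown. Every unknown labels some cell, and all its cells lie in one row. Let $P_i$ be defined by requiring that cells of row $i$ with the same label have the same entry. Let $P_j'$ be defined by the equations of colour $j$, each read on its own cells in column $j$. These equations use disjoint sets of cells, so $P_j'$ is nonempty.

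A matrix as in the statement gives a solution with all unknowns nonzero. Conversely, such a solution gives such a matrix, with the entry $1$ in each unlabelled cell.
\end{proof}

The next lemma is a standard kind of encoding; compare~\cite{BFS}.

\begin{lemma}\label{lem:rank}
Let $\varphi$ be a $3$-CNF formula with $k$ variables and $N$ clauses, let $\ell=1+k+2N$, and let $p\ge5$ be a prime. In polynomial time one can compute a nonempty affine space $\calL$ of $\ell\times\ell$ matrices over $\bbF_p$ such that $\varphi$ is satisfiable if and only if $\calL$ contains a matrix of the form $(x_iy_j)_{i,j}$.
\end{lemma}

\begin{proof}
Assign one of the indices $2,\dots,\ell$ to each variable and two to each clause. Let $\calL$ consist of the matrices $Z$ with $Z_{11}=1$ and $Z_{i1}=Z_{1i}=Z_{ii}$ for all $i$, and with
\[
\lambda_1+\lambda_2+\lambda_3=1+Z_{jj}+Z_{j'j'}
\]
for each clause. Here $j$ and $j'$ are the indices of the clause, and the $\lambda$'s are the values $Z_{ii}$ or $1-Z_{ii}$ of its literals. Each clause equation has its own free entries, so $\calL\ne\emptyset$.

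If $Z=(x_iy_j)\in\calL$, then $Z_{ii}^2=Z_{i1}Z_{1i}=Z_{ii}Z_{11}=Z_{ii}$, so the diagonal entries are $0$ or $1$. As $p\ge5$, the clause equations then hold over the integers, and $\varphi$ is satisfied. Conversely, a satisfying assignment extends to a vector $z\in\{0,1\}^\ell$ with $z(1)=1$ and $(z(i)z(j))_{i,j}\in\calL$.
\end{proof}

For a nonempty finite set $I$, let
\[
Q_I=\langle\,\tau,\ g_i\ (i\in I)\mid \tau^4=g_i^5=[g_i,g_j]=1,\ \tau^{-1}g_i\tau=g_i^2\,\rangle\cong\bbF_5^I{:}\bbF_5^\times.
\]
This is a subdirect product of $|I|$ copies of $\AGL_1(5)$, and has order $4\cdot5^{|I|}$. Let $V=V_0\oplus V_1\oplus V_2$ be a vector space over $\bbF_5$. A family $(X_i)_{i\in I}$ of endomorphisms of $V$ is \emph{admissible} if its members commute and
\[
V_0X_i\subseteq V_1,\qquad V_1X_i\subseteq V_2,\qquad V_2X_i=0\qquad\text{for all }i\in I.
\]

\begin{lemma}\label{lem:graded}
The representations of $Q_I$ on $V$ in which $\tau$ acts on $V_d$ as the scalar $2^d$, for $d=0,1,2$, are precisely those given by $g_i\mapsto1+X_i+X_i^2/2$ with $(X_i)_{i\in I}$ admissible.
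\end{lemma}

\begin{proof}
Truncate the exponential and logarithm series after degree $4$. Their usual identities in one variable $x$ hold in $\bbF_5[x]/(x^5)$, because no denominator is divisible by $5$.

Consider a representation as in the statement, and identify group elements with their matrices. As $(g_i-1)^5=0$, we may put $X_i=\log g_i$. The $X_i$ commute, $g_i=\exp X_i$, and
\[
\tau^{-1}X_i\tau=\log(g_i^2)=2X_i.
\]
Thus for $v\in V_d$ we have $(vX_i)\tau=2(v\tau)X_i=2^{d+1}vX_i$. The scalars $1,2,2^2,2^3$ are distinct in $\bbF_5$, and $2^3$ is not an eigenvalue of $\tau$. Hence the family is admissible. In particular $X_i^3=0$, and so $g_i=1+X_i+X_i^2/2$.

Conversely, for an admissible family the maps $\exp X_i$ commute and have order dividing $5$. Moreover $\tau^{-1}(\exp X_i)\tau=\exp(2X_i)=(\exp X_i)^2$. So the defining relations of $Q_I$ hold.
\end{proof}

\section{Partial representations}\label{sec:partial}

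A \emph{partial representation} is a triple $(Q,V,\calC)$, where $Q$ is a group, $V$ is a finite vector space over a prime field $\bbF_p$, and $\calC\subseteq V\times Q\times V$. A \emph{completion} is a linear right action of $Q$ on $V$ such that $f\cdot g=f'$ for all $(f,g,f')\in\calC$. Let $Y$ be the dual space of $V$, and write $\langle f,y\rangle$ for the pairing between $V$ and $Y$.

\begin{construction}\label{con:graph}
Let $(Q,V,\calC)$ be a partial representation, and put $t=|\calC|+\dim V$. Assume the following:
\begin{enumerate}[(C1)]
\item there is a generating set $S$ of $Q$ such that $(0,x,0)\in\calC$ for all $x\in S$, and $S$ contains elements $a$, $b$ and $ab$ with $ab\ne ba$;
\item $|Q|\ge4t+7$.
\end{enumerate}
Let $\Omega=Q\times Y$. Let $E_0$ be the equality relation on $\Omega$, and let $E_1,\dots,E_t$ be the following relations, in any order: one relation
\begin{equation}\label{eq:trans}
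\{((u,y),(u,y+y_0))\mid u\in Q,\ y\in Y\}
\end{equation}
for each $y_0$ in a fixed basis of $Y$, and one relation
\begin{equation}\label{eq:link}
\{((u,y),(gu,y'))\mid u\in Q,\ y,y'\in Y,\ \langle f,y'\rangle=\langle f',y\rangle\}
\end{equation}
for each $(f,g,f')\in\calC$. Put $r=4t+5$. The graph $\Ga(Q,V,\calC)$ has vertex set $\Omega\times\bbZ_r$. Each \emph{layer} $\Omega\times\{x\}$ is a clique. The remaining edges join $(\omega,x)$ to $(\omega',x+i+1)$ whenever $0\le i\le t$ and $(\omega,\omega')\in E_i$.
\end{construction}

Let $W$ be the vector space of functions $w\colon Q\to Y$ such that
\begin{equation}\label{eq:W}
\langle f,w(gu)\rangle=\langle f',w(u)\rangle\qquad\text{for all }u\in Q\text{ and }(f,g,f')\in\calC.
\end{equation}
We let $w\in W$ and $q\in Q$ act on $\Omega$ by
\[
w\colon(u,y)\mapsto(u,y+w(u)),\qquad q\colon(u,y)\mapsto(uq,y).
\]
Then $qwq^{-1}$ is the function $w_q\colon u\mapsto w(uq)$, which again lies in $W$. So these permutations generate a semidirect product $G=W{:}Q$. The aim of this section is the following result.

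\begin{proposition}\label{prop:partial}
The graph $\Ga=\Ga(Q,V,\calC)$ is connected, and $\Aut(\Ga)=G\times\bbZ_r$. Moreover, $\Ga$ is a Cayley graph if and only if $(Q,V,\calC)$ has a completion.
\end{proposition}

We call the sets $\{u\}\times Y$ \emph{fibres}. For $x\in Q$, let $D_x$ be the relation on $\Omega$ consisting of all pairs $((u,y),(xu,y'))$. By (C1), $D_x$ is one of the $E_i$ whenever $x\in S$.

\begin{lemma}\label{lem:relations}
The permutations of $\Omega$ that preserve each of $E_1,\dots,E_t$ are the elements of $G$. No permutation of $\Omega$ maps each $E_i$ to its transpose.
\end{lemma}

\begin{proof}
Clearly $G$ preserves each $E_i$. Let $\sigma$ be any permutation that does so. Two points lie in the same fibre if and only if they have the same out-neighbours in $D_a$, so $\sigma$ permutes the fibres. The permutation induced on $Q$ commutes with left multiplication by each element of $S$, and is therefore right multiplication by some $q\in Q$. Since $\sigma$ preserves the relations~\eqref{eq:trans}, it commutes with the addition of any vector of $Y$. Thus $\sigma$ has the form $(u,y)\mapsto(uq,y+w(u))$ for some function $w\colon Q\to Y$. Applying $\sigma$ to the pair $((u,0),(gu,0))$ of the relation~\eqref{eq:link} gives~\eqref{eq:W}. Hence $\sigma\in G$.

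The transpose of $D_x$ is $D_{x^{-1}}$, and the composite of $D_b$ followed by $D_a$ is $D_{ab}$. A permutation transposing $D_a$, $D_b$ and $D_{ab}$ would therefore give $D_{a^{-1}b^{-1}}=D_{(ab)^{-1}}$. This contradicts $ab\ne ba$.
\end{proof}

\begin{lemma}\label{lem:aut}
The graph $\Ga$ is connected, and $\Aut(\Ga)=G\times\bbZ_r$, acting coordinatewise.
\end{lemma}

\begin{proof}
The layers are cliques and consecutive layers are joined by a perfect matching, so $\Ga$ is connected. It is clear that $G\times\bbZ_r\le\Aut(\Ga)$.

Each $E_i$ has in-valency and out-valency at most $|Y|$. So a vertex has at most $2(t+1)|Y|$ neighbours outside its layer, and two vertices in different layers have at most $4(t+1)|Y|$ common neighbours. Two vertices in the same layer have at least $|Q||Y|-2$ common neighbours, which is a larger number by (C2). Hence every automorphism of $\Ga$ permutes the layers.

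Each $E_i$ is nonempty. So the layers $x$ and $x'$ are joined by an edge if and only if their distance in the cycle $\bbZ_r$ lies between $1$ and $t+1$. In the resulting graph on $\bbZ_r$, the closed neighbourhoods of two vertices at cyclic distance $j$ meet in $2t+3-j$ points, because $r=4(t+1)+1$. Thus cyclic distance is preserved, and an automorphism of $\Ga$ acts on the layers as $x\mapsto\pm x+c$ for some $c$.

The edges between consecutive layers are given by $E_0$. So the automorphism has the form $(\omega,x)\mapsto(\omega^\sigma,\pm x+c)$, with $\sigma$ independent of $x$. If the sign is $-$, then $\sigma$ maps each $E_i$ to its transpose, which Lemma~\ref{lem:relations} forbids. Hence the sign is $+$. Then $\sigma$ preserves each $E_i$, and so $\sigma\in G$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:partial}$]
If $R\le G$ is regular on $\Omega$, then $R\times\bbZ_r$ is regular on the vertices of $\Ga$. Conversely, in a regular subgroup of $G\times\bbZ_r$, the stabilizer of a layer lies in $G$ and is regular on $\Omega$. By Lemma~\ref{lem:aut} and Sabidussi's theorem, it remains to show that $G$ has a regular subgroup if and only if there is a completion.

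Let $R\le G$ be regular on $\Omega$, and put $M=R\cap W$. The quotient $G/W\cong Q$ acts regularly on the set of fibres, and $R$ is transitive on this set. Hence $G=RW$ and $|M|=|\Omega|/|Q|=|Y|$. As $M$ is normalized by $R$ and by the abelian group $W$, it is normal in $G$. No nonidentity element of $M$ fixes a point, so the linear map $M\to Y$ given by $w\mapsto w(1)$ is injective, and therefore bijective.

For $y\in Y$, let $w^y$ be the element of $M$ with $w^y(1)=y$, and define $qy=w^y(q)$ for $q\in Q$. The function $(w^y)_q$ lies in $M$ and has value $qy$ at $1$, so it equals $w^{qy}$. Evaluating at $q'$ gives $q'(qy)=(q'q)y$. We have thus defined a linear left action of $Q$ on $Y$. Let $Q$ act on $V$ on the right by $\langle f\cdot q,y\rangle=\langle f,qy\rangle$. For $(f,g,f')\in\calC$ and $y\in Y$, equation~\eqref{eq:W} with $u=1$ gives
\[
\langle f\cdot g,y\rangle=\langle f,w^y(g)\rangle=\langle f',w^y(1)\rangle=\langle f',y\rangle.
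\]
So this action is a completion.

Conversely, take a completion and the dual left action of $Q$ on $Y$. For $y\in Y$ define $w^y(u)=uy$. Then $\langle f,guy\rangle=\langle f\cdot g,uy\rangle=\langle f',uy\rangle$ for $(f,g,f')\in\calC$, and so $w^y\in W$. Since $(w^y)_q=w^{qy}$, the subgroup $M=\{w^y\mid y\in Y\}$ is normalized by $Q$. The group $MQ$ is transitive on $\Omega$ and has order $|\Omega|$, so it is regular.
\end{proof}

\section{Proof of Theorem~\ref{thm:graph}}\label{sec:graph}

We pass from formulas to partial representations through an intermediate problem. Let $A$ be a vector space over $\bbF_5$ and let $J$ be a finite set. A \emph{bilinear system} on $(A,J)$ has an unknown vector $x_a\in A$ and an unknown linear map $M_a\colon A\to A$ for each $a\in J$. It consists of conditions of three kinds:
\begin{enumerate}[(S1)]
\item $x_a=x$, for given $a\in J$ and $x\in A$;
\item $eM_a=e'$, for given $a\in J$ and $e,e'\in A$;
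\item $x_aM_b-x_bM_a=c$, for given distinct $a,b\in J$ and $c\in A$.
\end{enumerate}
We require that each unordered pair $\{a,b\}$ occurs in at most one condition of kind (S3). A map $M_a$ can be prescribed completely by $\dim A$ conditions of kind (S2).

The point of the next lemma is that $m^2$ unknown entries are handled with $\dim A$ and $|J|$ only linear in $m$.

\begin{lemma}\label{lem:system}
Let $\varphi$ and $m$ be as in Lemma~$\ref{lem:grid}$. In time polynomial in $m$, one can compute a bilinear system with $\dim A=2m$, $|J|=7m$ and $O(m^2)$ conditions that has a solution if and only if $\varphi$ is satisfiable.
\end{lemma}

\begin{proof}
Let $P_i$ and $P_j'$ be given by Lemma~\ref{lem:grid}. Take $A=\bbF_5^m\oplus\bbF_5^m$, and let $J$ consist of the symbols $\rho_i$, $\gamma_i$, $\delta_i$, $\hat\rho_i$, $\hat\gamma_i$, $\hat\delta_i$ and $\eta_i$ for $1\le i\le m$. We impose four groups of conditions.

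\vskip0.05in
\noindent\underline{Rows and columns.} For $a=\rho_i$, $\gamma_i$ or $\delta_i$, let $L_a$ be $P_i\times0$, $P_i'\times0$ or $0\times\bbF_5^m$, respectively. Choose a linear map $\pi_a\colon A\to A$ and a vector $c_a\in A$ with $L_a=\{x\in A\mid x\pi_a=c_a\}$. Impose
\[
x_{\hat a}=0,\qquad M_{\hat a}=\pi_a,\qquad x_aM_{\hat a}-x_{\hat a}M_a=c_a.
\]
The effect is that $x_{\rho_i}=(r_i,0)$, $x_{\gamma_j}=(s_j,0)$ and $x_{\delta_i}=(0,z_i)$, where $r_i\in P_i$, $s_j\in P_j'$ and $z_i\in\bbF_5^m$.

\vskip0.05in
\noindent\underline{Transposition.} Prescribe $(x,y)M_{\rho_i}=(x,y)M_{\gamma_i}=(x(i)e_1,0)$ for all $(x,y)\in A$. For all $i$ and $j$ impose
\[
x_{\rho_i}M_{\gamma_j}-x_{\gamma_j}M_{\rho_i}=0.
\]
This says that $r_i(j)=s_j(i)$. So the matrix with rows $r_i$ has columns $s_j$.

\vskip0.05in
\noindent\underline{Diagonal maps.} Prescribe $x_{\eta_l}=(e_l,0)$ and $(x,y)M_{\eta_l}=(y(l)e_l,0)$ for all $(x,y)\in A$. For all $l$ and $i$ impose
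\[
x_{\eta_l}M_{\delta_i}-x_{\delta_i}M_{\eta_l}=0.
\]
This says that $(e_l,0)M_{\delta_i}=(z_i(l)e_l,0)$.

\vskip0.05in
\noindent\underline{Nonzero entries.} For all $i$ impose
\[
x_{\rho_i}M_{\delta_i}-x_{\delta_i}M_{\rho_i}=(\mathbf 1,0).
\]
As $x_{\delta_i}M_{\rho_i}=0$, this says that $r_i(l)z_i(l)=1$ for all $l$.

\vskip0.05in
A solution therefore gives a matrix as in Lemma~\ref{lem:grid}. Conversely, given such a matrix, let $r_i$ and $s_j$ be its rows and columns, and put $z_i(l)=r_i(l)^{-1}$ and $(x,y)M_{\delta_i}=(\sum_lx(l)z_i(l)e_l,0)$. Together with the prescribed values, these form a solution.
\end{proof}

\begin{lemma}\label{lem:encode}
Consider a bilinear system on $(A,J)$ with $k$ conditions, and let $I=J\cup\{*\}$, where $*\notin J$. In polynomial time one can compute a space $V$ and a set $\calC$ with
\[
\dim V=2(\dim A+|J|)+3\qquad\text{and}\qquad|\calC|=O(k+\dim V)
\]
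such that $(Q_I,V,\calC)$ satisfies \textup{(C1)}, and has a completion if and only if the system has a solution.
\end{lemma}

\begin{proof}
Let $V_0=\langle v\rangle$ and $V_1=A\oplus\langle\eps_i\mid i\in I\rangle$, where $v$ and the $\eps_i$ are new basis vectors. Let $V_2$ be a copy of $V_1$, with an isomorphism $f\mapsto\overline f$ from $V_1$ to $V_2$. Put $V=V_0\oplus V_1\oplus V_2$.

Place in $\calC$ the triples $(0,x,0)$ for $x\in\{\tau,g_*\tau\}\cup\{g_i\mid i\in I\}$. These give (C1) and hold in every representation. Also place in $\calC$ the triples $(f,\tau,2^df)$, for $f$ in a basis of $V_d$ and $d=0,1,2$. By Lemma~\ref{lem:graded}, the completions of the triples chosen so far correspond to the admissible families $(X_i)_{i\in I}$.

For $f\in V_1$ and $f'\in V_2$, the triple $(f,g_i,f+f')$ expresses the equation $fX_i=f'$. For $f'\in V_1$ and $f''\in V_2$, the triple $(v,g_i,v+f'+f''/2)$ expresses the two equations $vX_i=f'$ and $vX_i^2=f''$. We add triples expressing the following:
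\begin{enumerate}[(P1)]
\item $vX_*=\eps_*$, $\ vX_*^2=\overline{\eps_*}$, $\ AX_*=0$, and $\eps_iX_*=\eps_*X_i=\overline{\eps_i}$ for all $i\in I$;
\item $vX_a=\eps_a+x$ and $vX_a^2=0$, for each condition $x_a=x$;
\item $eX_a=\overline{e'}$, for each condition $eM_a=e'$;
\item $\eps_aX_b=0$ and $\eps_bX_a=\overline c$, for each condition $x_aM_b-x_bM_a=c$.
\end{enumerate}

Suppose that an admissible family satisfies (P1)--(P4). For $a\in J$ we have
\[
(vX_a)X_*=(vX_*)X_a=\overline{\eps_a}=\eps_aX_*.
\]
The kernel of $X_*$ on $V_1$ is $A$, so $vX_a=\eps_a+x_a$ for some $x_a\in A$. Define $M_a\colon A\to A$ by
\[
eX_a\equiv\overline{eM_a}\pmod{\langle\overline{\eps_i}\mid i\in I\rangle}\qquad\text{for }e\in A.
\]
The conditions of kinds (S1) and (S2) follow from (P2) and (P3). For a condition of kind (S3), by (P4) the equation $vX_aX_b=vX_bX_a$ reads $x_aX_b=\overline c+x_bX_a$. Hence $x_aM_b-x_bM_a=c$.

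Conversely, suppose that the system has a solution. Let every $X_i$ vanish on $V_2$, and define $X_*$ by (P1). For $a\in J$ put
\[
vX_a=\eps_a+x_a,\qquad\eps_*X_a=\overline{\eps_a},\qquad eX_a=\overline{eM_a}\quad(e\in A).
\]
It remains to define $\eps_aX_b$ for $a,b\in J$. If $\{a,b\}$ occurs in a condition of kind (S3), use (P4). Otherwise, and in particular if $a=b$, put $\eps_aX_b=-\overline{x_aM_b}$, so that $vX_aX_b=0$. Now (P1)--(P4) hold.

A product of two of the $X_i$ vanishes on $V_1\oplus V_2$, so commutativity needs to be checked only on $v$. We have $vX_aX_*=\overline{\eps_a}=vX_*X_a$ for $a\in J$. If $\{a,b\}$ occurs in a condition of kind (S3), then $vX_aX_b=vX_bX_a$ is that condition. For all other $a,b\in J$, both sides are zero. Thus the family is admissible, and it gives a completion.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:graph}$]
Take $m=\max\{26\lceil\sqrt N\rceil,m_0\}$, where $m_0$ is an absolute constant to be chosen. Lemmas~\ref{lem:system} and~\ref{lem:encode} give a partial representation $(Q,V,\calC)$ over $\bbF_5$ that satisfies (C1), and that has a completion if and only if $\varphi$ is satisfiable. Its parameters are
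\[
|Q|=4\cdot5^{7m+1},\qquad\dim V=18m+3,\qquad t=|\calC|+\dim V=O(m^2).
\]
So (C2) holds if $m_0$ is large enough. The graph $\Ga=\Ga(Q,V,\calC)$ has
\[
4\cdot5^{25m+4}(4t+5)=2^{O(\sqrt N)}
\]
vertices, and can be written down in time $2^{O(\sqrt N)}$. By Proposition~\ref{prop:partial}, it is connected, it satisfies~(c), and its automorphism group $(W{:}Q)\times\bbZ_r$ is solvable.

The space $W$ is the solution set of the linear system~\eqref{eq:W}, which has $|Q|\dim V$ unknowns. So a basis of $W$, and with it a generating set of $\Aut(\Ga)$, can be computed in time $2^{O(\sqrt N)}$. If $\Ga$ is vertex-transitive, we return it.

If $\Ga$ is not vertex-transitive, then it is not a Cayley graph, and so $\varphi$ is unsatisfiable. In this case we return the generalized Petersen graph $G(13,5)$ instead. This graph is connected and vertex-transitive on $26$ vertices, and its automorphism group is the Frobenius group $13{:}4$ by~\cite{FGW}. The only subgroup of order $26$ contains all the involutions, including those that fix a vertex. So $G(13,5)$ is not a Cayley graph.
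\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:eth}$]
Let $\delta>0$ be such that formulas with $N$ clauses cannot be decided in time $O(2^{\delta N})$. Let $C$ be such that the graphs in Theorem~\ref{thm:graph} have at most $2^{C\sqrt N}$ vertices. An algorithm running in time $O(n^{c\log n})$ on these graphs would decide satisfiability in time $2^{cC^2N+O(\sqrt N)}$. This is impossible if $c<\delta/C^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:group}}\label{sec:group}

A regular subgroup can be given by the list of its elements, and membership in a permutation group can be tested in polynomial time~\cite{FHL}. So both versions of the problem lie in NP.

Let $\varphi$ be a $3$-CNF formula, and let $\ell$ be as in Lemma~\ref{lem:rank}. Put $D=3(\ell+1)^2$, and choose a prime $p$ with $2D<p\le4D$. Write the affine space of Lemma~\ref{lem:rank} as $\calL=Z^0+\calL_0$, with $\calL_0$ a linear subspace. We shall construct a transitive $p$-group of degree $p^4$. It will have an elementary abelian regular subgroup if $\varphi$ is satisfiable, and no regular subgroup otherwise.

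\subsection{The group}

We work with polynomials over $\bbF_p$ in variables $u$ and $w$, and write $\partial_1$ and $\partial_2$ for the derivatives with respect to $u$ and $w$. Let $\Pi_d$ be the space of polynomials of degree at most $d$. The \emph{$u$-exponents} of a polynomial are the exponents of $u$ in its monomials. All the polynomials below have degree less than $p$. In particular, one of degree $d\ge1$ has a partial derivative of degree exactly $d-1$.

For $1\le i,j\le\ell$ put
\[
k_i=3i,\qquad l_j=3(\ell+1)j,\qquad\alpha_i=u^{k_i}w^{D-k_i},\qquad\beta_j=u^{l_j}w^{D-l_j}.
\]
Then $k_i<l_j\le D-3$, and the sums $k_i+l_j$ are pairwise distinct. Writing $\{\alpha,\beta\}=\partial_1\alpha\,\partial_2\beta-\partial_2\alpha\,\partial_1\beta$, we have
\[
\{\alpha_i,\beta_j\}=D(k_i-l_j)\,u^{k_i+l_j-1}w^{2D-k_i-l_j-1}\ne0.
\]
So the linear map $\Theta(Z)=\sum_{i,j}Z_{ij}\{\alpha_i,\beta_j\}$ is injective. Its values are homogeneous of degree $2D-2$, with all $u$-exponents congruent to $2$ modulo $3$.

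Integrate monomial by monomial with respect to $u$. This gives a polynomial $\omega$ with $\partial_1\omega=\Theta(Z^0)$ and a space $E$ with $\partial_1E=\Theta(\calL_0)$. Both $\omega$ and the members of $E$ are homogeneous of degree $2D-1$, with all $u$-exponents divisible by $3$. Define
\begin{align*}
\mathcal U&=\Pi_{D-2}+\langle\partial_1\alpha_i,\partial_2\alpha_i\mid1\le i\le\ell\rangle,\\
\mathcal V&=\Pi_{D-2}+\langle\partial_1\beta_j,\partial_2\beta_j\mid1\le j\le\ell\rangle,\\
\mathcal W&=\Pi_{2D-2}+E.
\end{align*}
These spaces are closed under $\partial_1$ and $\partial_2$, and $\mathcal U\mathcal V\subseteq\mathcal W$.

Take two more variables $y$ and $z$, and consider the following derivations of $\bbF_p[u,w,y,z]$, acting on the left:
\[
\Delta_1=\partial_1,\qquad\Delta_2=\partial_2+\omega\partial_z,\qquad K(a,b,c)=b\,\partial_y+(ay+c)\partial_z,
\]
where $a\in\mathcal U$, $b\in\mathcal V$ and $c\in\mathcal W$. Their brackets are
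\begin{equation}\label{eq:brackets}
\begin{aligned}
{}[\Delta_1,\Delta_2]&=K(0,0,\Theta(Z^0)),\\
[\Delta_i,K(a,b,c)]&=K(\partial_ia,\partial_ib,\partial_ic),\\
[K(a,b,c),K(a',b',c')]&=K(0,0,ba'-b'a).
\end{aligned}
\end{equation}
So the $K(a,b,c)$ form an ideal $\frk$ in the Lie algebra $\frg=\langle\Delta_1,\Delta_2\rangle\oplus\frk$. Let $\frh$ be the subalgebra of derivations in $\frg$ whose coefficients all vanish at the origin. It has codimension $4$ and lies in $\frk$.

Give $u,w,y,z$ the weights $1,1,D,2D$. Every element of $\frg$ strictly lowers weighted degree. Hence $\frg$ acts faithfully on the space of polynomials of weighted degree at most $2D$, which has dimension $O(D^2)$, and every product of $2D+1\le p$ elements of $\frg$ is zero on this space. Theorem~\ref{thm:lazard} gives $p$-groups $G=\exp\frg$ and $H=\exp\frh$ with $|G:H|=p^4$. Let $G$ act on the cosets of $H$.

This action is faithful. Otherwise $H$ would contain a nontrivial central element of $G$, and so $\frh$ would contain a nonzero central element $K(a,b,c)$ of $\frg$. Commuting with $\Delta_1$ and $\Delta_2$ makes $a$, $b$ and $c$ constant. Then $b=c=0$ by the definition of $\frh$, and commuting with $K(0,1,0)$ gives $a=0$, a contradiction.

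The exponentials of a basis of $\frg$ generate $G$, and membership in $H$ is tested by taking a logarithm. So the $p^4$ cosets can be listed, and generating permutations of $G$ computed, in polynomial time. Finally, $\exp\frr$ is regular if and only if it has order $p^4$ and meets $H$ trivially, that is, if and only if $\frg=\frr\oplus\frh$.

\subsection{The regular subgroups}

The next two lemmas complete the proof of Theorem~\ref{thm:group}.

\begin{lemma}
If $\varphi$ is satisfiable, then $G$ has an elementary abelian regular subgroup.
\end{lemma}

\begin{proof}
Take $(x_iy_j)\in\calL$, and put $\alpha=\sum_ix_i\alpha_i$ and $\beta=\sum_jy_j\beta_j$. Then $\{\alpha,\beta\}=\Theta(Z^0)+\partial_1c$ for some $c\in E$. Let $\frr$ be spanned by
\[
\Delta_1+K(\partial_1\alpha,\partial_1\beta,0),\quad\Delta_2+K(\partial_2\alpha,\partial_2\beta,c),\quad K(0,1,\alpha),\quad K(0,0,1).
\]
By~\eqref{eq:brackets}, the bracket of the first two is $K(0,0,\Theta(Z^0)+\partial_1c-\{\alpha,\beta\})=0$. The bracket of the $i$-th with the third, for $i=1,2$, is $K(0,0,\partial_i\alpha-\partial_i\alpha)=0$. The fourth is central. At the origin these derivations are $\partial_1$, $\partial_2$, $\partial_y$ and $\partial_z$. So $\frr$ is an abelian complement to $\frh$, and $\exp\frr$ is as required.
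\end{proof}

\begin{lemma}
If $G$ has a regular subgroup, then $\varphi$ is satisfiable.
\end{lemma}

\begin{proof}
Let $\frr$ be a subalgebra with $\frg=\frr\oplus\frh$. Since $\frh\subseteq\frk$, it contains elements
\[
d_i=\Delta_i+K(a_i,b_i,c_i)\qquad(i=1,2),
\]
and $\frr_0=\frr\cap\frk$ has dimension $2$. For $K(a,b,c)\in\frr_0$ we have
\begin{equation}\label{eq:ad}
[d_i,K(a,b,c)]=K(\partial_ia,\ \partial_ib,\ \partial_ic+b_ia-ba_i)\in\frr_0.
\end{equation}

We first bound the degrees in $\frr_0$. The first components of its elements form a space of dimension at most $2$ that is closed under differentiation, so they have degree at most $1$. The same holds for the second components. Hence $b_ia-ba_i$ has degree at most $D$ in~\eqref{eq:ad}. If a third component had degree $d\ge D+3$, then two applications of~\eqref{eq:ad} would give third components of degrees $d-1$ and $d-2$, contradicting $\dim\frr_0=2$. So the third components have degree at most $D+2$, which is less than $2D-2$.

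We apply these bounds to the element
\[
[d_1,d_2]=K\big(\partial_1a_2-\partial_2a_1,\ \ \partial_1b_2-\partial_2b_1,\ \ \Theta(Z^0)+\partial_1c_2-\partial_2c_1+b_1a_2-b_2a_1\big)
\]
of $\frr_0$. Let $\bar a_i$ and $\bar b_i$ be the homogeneous parts of degree $D-1$ of $a_i$ and $b_i$, and let $\bar c_i\in E$ be the homogeneous part of degree $2D-1$ of $c_i$. The first component gives $\partial_1\bar a_2=\partial_2\bar a_1$. By Euler's identity, $\alpha=(u\bar a_1+w\bar a_2)/D$ then satisfies $\partial_1\alpha=\bar a_1$ and $\partial_2\alpha=\bar a_2$.

The $u$-exponents of $\bar a_1$ and $\bar a_2$ are among the numbers $k_i-1$ and $k_i$, so none is congruent to $1$ modulo $3$. Those of $\alpha$ are among the numbers $k_i-1$, $k_i$ and $k_i+1$. An exponent $k_i+1$ in $\alpha$ would survive in $\partial_2\alpha$, and an exponent $k_i-1$ would give $k_i-2$ in $\partial_1\alpha$. Neither is possible, so $\alpha=\sum_ix_i\alpha_i$ for some scalars $x_i$. In the same way, $\bar b_1=\partial_1\beta$ and $\bar b_2=\partial_2\beta$ for some $\beta=\sum_jy_j\beta_j$.

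The part of degree $2D-2$ of the third component vanishes, and so
\[
\{\alpha,\beta\}=\Theta(Z^0)+\partial_1\bar c_2-\partial_2\bar c_1.
\]
The $u$-exponents of $\partial_2\bar c_1$ are divisible by $3$, while those of the other three terms are congruent to $2$ modulo $3$. Therefore $\partial_2\bar c_1=0$, and
\[
\Theta\big((x_iy_j)_{i,j}\big)=\{\alpha,\beta\}\in\Theta(Z^0)+\partial_1E=\Theta(\calL).
\]
As $\Theta$ is injective, $(x_iy_j)_{i,j}\in\calL$. By Lemma~\ref{lem:rank}, the formula $\varphi$ is satisfiable.
\end{proof}

\end{document}
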